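\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\ocap}{ocap}
\DeclareMathOperator{\Spoke}{Spoke}
\DeclareMathOperator{\Noise}{Noise}
\DeclareMathOperator{\dist}{dist}

\title{Finite topological entropy can always be lowered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the question of Shub and Weiss on lowering topological entropy for
all systems of finite entropy. If a continuous \(\Z^k\)-action on a compact
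metrizable space has entropy \(h<\infty\), then every number in \([0,h]\) is
the entropy of a factor. We also prove that a system is an inverse limit of
finite entropy systems if and only if some compatible metric has zero metric
mean dimension. Nothing is assumed about dimension, periodic points or markers.
The factors are built from subsystems of hub-and-spoke systems. Their radii are
rounded at thresholds which are moved by a random linear filter applied to the
orbit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An ergodic measure preserving transformation of entropy \(h\) has factors of
every entropy in \([0,h]\). In~\cite{SW}, Shub and Weiss asked whether
topological entropy can likewise be lowered by passing to a continuous factor.
This question was one of the starting points of mean dimension theory.

Fix \(k\geq1\). By a system \((X,T)\) we mean a continuous action of \(\Z^k\)
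on a compact metrizable space; the case \(k=1\) is the one considered
in~\cite{SW}. A point is periodic if its orbit is finite. Put
\[
B_p=[-p,p]^k\cap\Z^k,
\qquad
b_p=|B_p|,
\]
so that \(b_{2p}\leq2^kb_p\). For a compatible metric \(d\), let
\[
d_p(x,y)=\max_{n\in B_p}d(T^nx,T^ny),
\]
and let \(N(X,d_p,s)\) be the least number of open sets of \(d_p\)-diameter
less than \(s\) needed to cover \(X\). The quantity
\[
S(X,T,d,s)=\lim_{p\to\infty}\frac{\log N(X,d_p,s)}{b_p}
\]
increases to \(\htop(X)\) as \(s\searrow0\). Its rate of growth is measured by
the lower metric mean dimension~\cite{LW},
\[
\underline{\mdim}_M(X,T,d)
=\liminf_{s\searrow0}\frac{S(X,T,d,s)}{\log(1/s)},
\]
and by \(\overline{\mdim}_M(X,T,d)\), defined with \(\limsup\). The orbit
capacity of a set \(E\subset X\) is
\[
\ocap(E)=\limsup_{m\to\infty}\ \sup_{x\in X}
\frac{\#\{n\in B_m:T^nx\in E\}}{b_m}.
\]

Shub and Weiss constructed factors of small entropy from open sets whose
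boundaries have orbit capacity zero. A system with a basis of such sets is said
to have the small boundary property. Lindenstrauss proved in~\cite{Lin95} that
a homeomorphism of a finite-dimensional space has factors of all intermediate
entropies. He also gave infinite-dimensional systems whose entropy cannot be
lowered. These have infinite entropy, which leaves the following case of the
question of~\cite{SW}.

\begin{Question}\label{question lowering}
Does every system with \(0<\htop(X)<\infty\) have a nontrivial factor of
smaller entropy? Does it have factors of all smaller entropies?
\end{Question}

A companion problem, studied in \cite{Lin99} and \cite{GLT}, concerns systems
of infinite entropy.

\begin{Question}\label{question limits}
Which systems are inverse limits of systems of finite entropy?
\end{Question}

For extensions of infinite minimal \(\Z\)-systems, Lindenstrauss~\cite{Lin99}
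showed that zero mean dimension is equivalent to the small boundary property,
and to being such an inverse limit. Finite entropy implies zero mean dimension,
so finite entropy can be lowered in this class. The proof uses only the marker
property (see~\cite{Gut}): for every finite \(F\subset\Z^k\), some open set
meets every orbit and has pairwise disjoint translates under \(F\). Gutman,
Lindenstrauss and Tsukamoto~\cite{GLT} extended the characterization to
\(\Z^k\)-actions with the marker property. Among more recent results,
Shi~\cite{Shi} lowers mean dimension under the marker property, and
Meyerovitch~\cite{Mey} identifies the small boundary property with the
vanishing of a new dynamical dimension; see also \cite{DGL,GPW}.

Finite entropy implies neither the marker property nor the small boundary
property: an arc of fixed points rules out both. Markers can also be absent in
aperiodic systems~\cite{TTY}. As far as we know, both questions have remained
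open for general systems, already for \(k=1\). We answer them by means of the
following condition.

\begin{Definition}
A system \((X,T)\) is \emph{metrically small} if
\[
\inf_d\ \underline{\mdim}_M(X,T,d)=0,
\]
where \(d\) runs over the compatible metrics on \(X\).
\end{Definition}

\noindent
Since \(S(X,T,d,s)\leq\htop(X)\), every system of finite entropy is metrically
small. Our first theorem therefore gives a positive answer to
Question~\ref{question lowering}.

\begin{Theorem}\label{lowering theorem}
Let \((X,T)\) have finite entropy or, more generally, be metrically small.
\begin{enumerate}
\item Let \(x\in X\) be nonperiodic, let \(A\subset X\) be a closed set not
containing \(x\), and let \(\epsilon>0\). Then there is a factor map
\(\pi:X\to Z\) with \(\pi(x)\notin\pi(A)\) and \(\htop(Z)<\epsilon\).
\item For every factor \(X\to Y\) and every \(t\in[\htop(Y),\htop(X)]\), there
is an intermediate factor \(X\to Z\to Y\) with \(\htop(Z)=t\).
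\end{enumerate}
\end{Theorem}

For a continuous function \(f:X\to[0,1]\), write \(X_f\subset[0,1]^{\Z^k}\) for
the image of the map \(x\mapsto(f(T^nx))_{n\in\Z^k}\). With the shift action,
this is a factor of \(X\). The next theorem answers
Question~\ref{question limits}.

\begin{Theorem}\label{limit theorem}
For every system \((X,T)\), the following are equivalent:
\begin{enumerate}
\item \(X\) is an inverse limit of systems of finite entropy.
\item Some compatible metric \(d\) has \(\overline{\mdim}_M(X,T,d)=0\).
\item \(X\) is metrically small.
\item The functions \(f\) with \(\htop(X_f)<\infty\) are dense in
\(C(X,[0,1])\).
\end{enumerate}
\end{Theorem}

\noindent
The new implication is \((3)\Rightarrow(4)\); the others are standard. Our
method also shows that, in a metrically small system, only measures of zero
entropy can obstruct the small boundary property.

\begin{Theorem}\label{boundary theorem}
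A metrically small system has a basis of open sets whose boundaries are null
for every ergodic measure of positive entropy.
\end{Theorem}

Our factors can be described by the hub-and-spoke construction of Barak and
Lindenstrauss~\cite{BL}. Fix distinct unit vectors \(\xi_0,\xi_1\in\R^2\). For
a subshift \(Y\subset\{0,1\}^{\Z^k}\), called the base, set
\[
\Spoke(Y)=\bigl\{(t_n\xi_{y_n})_{n\in\Z^k}:y\in Y,\ t\in[0,1]^{\Z^k}\bigr\}.
\]
The numbers \(t_n\) are the radii, and the origin is the hub. Suppose that
\(f\) vanishes outside an open set \(V\), and let \(Y_V\) be the closure of the
set of itineraries \((1_V(T^nx))_n\). Multiplication by \(\xi_1\) embeds
\(X_f\) in \(\Spoke(Y_V)\). If \(V\) is rarely visited, then the base has small
entropy, and the difficulty lies in the radii. They cannot be left free: it is
shown in~\cite{BL}, for \(k=1\), that when \(Y\) has an invariant measure of
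full support, all nontrivial factors of \(\Spoke(Y)\) have infinite entropy.

The idea is to convert entropy into continuous
parameters, whose number is proportional to the length of an orbit segment.
Similarly, in~\cite{BL}, independence in the base produces a cube of radii, and the cube gives a
lower bound for mean dimension. We use a conversion of this kind to get an
upper bound. We round the radii to a grid, with a threshold that depends
on the nearby radii through a linear filter. Unless a word of radii belongs to
a family of very small entropy, the filter moves the thresholds along it in
linearly many independent directions. A metrically small system has too few
orbit segments to follow such a movement. Hence, at each scale, nearly every
radius is either predictable or lands exactly on the grid. It follows that each
spoke costs a bounded number of bits for all scales together.

\subsection*{Remarks:}
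\begin{enumerate}
\item No theorem of \cite{BL} enters the proofs. The conversion of entropy into
parameters is carried out here by Fourier analysis, in place of independence
sets.
\item Producing a factor from a function of Cantor staircase type is the method
of \cite{SW,Lin95,Lin99}. Playing a random choice of thresholds against
covering numbers comes from~\cite{LW}. Union bounds over random linear
measurements are familiar from embedding theory~\cite{SYC}, and random filters
from compressed sensing~\cite{Rom}.
\end{enumerate}

\section{Noisy words give a linear number of parameters}

In this section we divide words into two types. There are few words of the
first type, and words of the second type are sensitive to a random filter.

Identify \(B_{2p}\) with the group \(\Gamma_p=(\Z/(4p+1)\Z)^k\). For
\(y:\Gamma_p\to\R\) and a character \(\chi\) of \(\Gamma_p\), put
\(\widehat y(\chi)=\sum_ny_n\overline{\chi(n)}\). We write \(\|\cdot\|\) for the
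Euclidean norm, and distances between words are Euclidean. Let
\(\Sigma_p(\delta)\subset\mathbb C^{B_p}\) be the set of restrictions to
\(B_p\) of linear combinations of at most \(\delta b_p\) characters of
\(\Gamma_p\).

\begin{Definition}
A word \(v\in[0,1]^{B_p}\) is \emph{\((\delta,\kappa)\)-quiet} if
\[
\dist(v,\Sigma_p(\delta))<\kappa\sqrt{b_p}.
\]
Otherwise it is \emph{\((\delta,\kappa)\)-noisy}.
\end{Definition}

\begin{Lemma}\label{few quiet words}
Let \(\kappa,\epsilon\in(0,1)\). If \(\delta>0\) is small enough, then for
every \(p\) the \((\delta,\kappa)\)-quiet words in \([0,1]^{B_p}\) are covered
by at most \(e^{\epsilon b_p}\) balls in \(\R^{B_p}\) of radius
\(2\kappa\sqrt{b_p}\).
\end{Lemma}

\begin{proof}
Put \(m=\lfloor\delta b_p\rfloor\). The set \(\Sigma_p(\delta)\) is a union of
\[
\binom{b_{2p}}{m}\leq(2^ke/\delta)^{\delta b_p}
\]
subspaces of real dimension at most \(2m\). A quiet word is within
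\(\kappa\sqrt{b_p}\) of its orthogonal projection to one of them, and this
projection has norm at most \(\sqrt{b_p}\). In each subspace, the ball of
radius \(\sqrt{b_p}\) has a \(\kappa\sqrt{b_p}\)-net with at most
\((3/\kappa)^{2m}\) points. Take the real parts of the net points as centers.
Their number is at most
\[
\left(\frac{9\cdot2^ke}{\delta\kappa^2}\right)^{\delta b_p},
\]
which is at most \(e^{\epsilon b_p}\) for small \(\delta\).
\end{proof}

By a \emph{random filter} we mean a vector \(a\in\R^{B_p}\) whose entries are
independent centered Gaussian variables of variance \(1/b_p\).

\begin{Lemma}\label{many parameters}
For \(\delta,\kappa,\eta\in(0,1)\) there is \(c=c(k,\delta,\kappa,\eta)>0\)
with the following property. Let \(p\geq1\), \(y\in[0,1]^{B_{2p}}\) and
\(J\subset B_p\), with \(|J|\geq\eta b_p\). Suppose that every row of the
matrix
\[
M=(y_{j+n})_{j\in J,\ n\in B_p}
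\]
is \((\delta,\kappa)\)-noisy. Then \(M\) has at least \(cb_p\) singular values
that are at least \(\frac\kappa2\sqrt{b_p}\). Moreover, for all \(z\in\R^J\)
and \(s>0\), a random filter \(a\) satisfies
\begin{equation}\label{small ball}
\mathbb P\left(\|Ma-z\|\leq s\sqrt{b_p}\right)
\leq\left(\frac{4s}{\kappa\sqrt c}\right)^{cb_p}.
\end{equation}
\end{Lemma}

\begin{proof}
Write \(b=b_p\). Choose \(l_0\in\N\) with \(2^{-l_0}\leq\delta\), and set
\[
\tau=\kappa^2\eta/4,
\qquad
l_1=l_0+\lceil2\cdot4^k/\tau\rceil,
\qquad
c=\tau2^{-l_1}.
\]
For \(l\geq0\), let \(r_l\) be the number of characters with
\(|\widehat y(\chi)|^2>2^lb\). By Parseval's identity,
\[
\sum_{l\geq0}2^lr_l
\leq\frac2b\sum_\chi|\widehat y(\chi)|^2
\leq\frac{2b_{2p}^2}{b}
\leq2\cdot4^kb.
\]
Hence there is \(l\in[l_0,l_1]\) with
\[
r_l\leq\tau2^{-l}b\leq\delta b.
\]

Write \(y=y'+y''\), where \(y'\) is the part of the Fourier expansion of \(y\)
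coming from these \(r_l\) characters. This set of characters is closed under
conjugation, so \(y'\) and \(y''\) are real. Let \(M=M'+M''\) be the
corresponding decomposition of \(M\). For any \(u:\Gamma_p\to\R\), the matrix
\((u_{j+n})_{j,n\in\Gamma_p}\) is a convolution matrix up to the order of its
columns, so its singular values are the numbers \(|\widehat u(\chi)|\). Since
\(M'\) and \(M''\) are submatrices of such matrices,
\[
\operatorname{rank}M'\leq r_l,
\qquad
\|M''\|_{\mathrm{op}}^2\leq2^lb.
\]

Each row of \(M'\) belongs to \(\Sigma_p(\delta)\). As the rows of \(M\) are
noisy, each row of \(M''\) has norm at least \(\kappa\sqrt b\). Suppose that
exactly \(\nu''\) of the \(|J|\) singular values of \(M''\) are at least
\(\frac\kappa2\sqrt b\). The sum of the squares of the entries equals the sum
of the squares of the singular values, so
\[
\kappa^2b|J|\leq\nu''2^lb+\tfrac14\kappa^2b|J|.
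\]
Thus \(\nu''\geq3\tau2^{-l}b\). There is a subspace of dimension \(\nu''\) on
which \(\|M''v\|\geq\frac\kappa2\sqrt b\,\|v\|\), and \(M=M''\) on its
intersection with \(\ker M'\). By the min-max principle, the number \(\nu\) of
singular values of \(M\) that are at least \(\frac\kappa2\sqrt b\) satisfies
\[
\nu\geq\nu''-r_l\geq2\tau2^{-l}b\geq cb.
\]

The coordinates of \(Ma\) along the corresponding left singular vectors are
independent Gaussian variables of variance at least \(\kappa^2/4\). Their joint
density is at most \((\pi\kappa^2/2)^{-\nu/2}\). A ball of radius \(s\sqrt b\)
in \(\R^\nu\) has volume at most \((2\pi es^2b/\nu)^{\nu/2}\). Therefore the
probability in \eqref{small ball} is at most
\[
\left(\frac{4es^2b}{\kappa^2\nu}\right)^{\nu/2}
\leq\left(\frac{4s}{\kappa\sqrt c}\right)^{\nu}.
\]
This gives \eqref{small ball} when \(4s\leq\kappa\sqrt c\). For larger \(s\)
the inequality is trivial.
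\end{proof}

\section{Metric smallness implies that thresholds can avoid noise}

For a continuous function \(\psi:X\to[0,1]\), define the closed set
\[
\Noise_p(\psi,\delta,\kappa)
=\bigl\{x\in X:(\psi(T^nx))_{n\in B_p}
\text{ is }(\delta,\kappa)\text{-noisy}\bigr\}.
\]
The following statement is our substitute for the small boundary property.

\begin{Proposition}\label{threshold proposition}
Let \((X,T)\) be metrically small. Let \(A_-,A_+\subset X\) be disjoint closed
sets, let \(\psi:X\to[0,1]\) be continuous, and let
\(\delta,\kappa,\eta\in(0,1)\). For every sufficiently large \(p\) there is a
continuous function \(v:X\to[-1,1]\), equal to \(\pm1\) on a neighborhood of
\(A_\pm\), such that
\[
\ocap\bigl(\{|v|<1\}\cap\Noise_p(\psi,\delta,\kappa)\bigr)\leq\eta.
\]
\end{Proposition}

The proof uses one result from probability theory.

\begin{Lemma}[\v Sid\'ak {\cite{Sid}}]\label{Sidak}
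If \(\zeta_1,\ldots,\zeta_m\) are jointly Gaussian real random variables of
mean zero, then
\[
\mathbb P\bigl(|\zeta_i|\leq1\text{ for all }i\bigr)
\geq\prod_{i=1}^m\mathbb P\bigl(|\zeta_i|\leq1\bigr).
\]
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{threshold proposition}]
Let \(c=c(k,\delta,\kappa/2,\eta/2)\) be given by Lemma~\ref{many parameters}.
Choose a compatible metric \(d\) with
\begin{equation}\label{choice of metric}
\underline{\mdim}_M(X,T,d)<2^{-k-1}c.
\end{equation}
Choose Lipschitz functions \(\varphi:X\to[0,1]\) and \(w:X\to[-1,1]\) with
\[
|\varphi-\psi|\leq\kappa/2,
\qquad
w=\pm1\text{ on }A_\pm.
\]
Put \(U=(2^{k+3}/\eta)^{1/2}\). Truncate \(w\) to the interval
\([-\tanh U,\tanh U]\), apply \(\tanh^{-1}\), and call the resulting Lipschitz
function \(u\). Let \(L\) be a Lipschitz constant for both \(\varphi\) and
\(u\). None of these choices depends on \(p\).

Given \(p\), write \(b=b_p\) and \(K=\Noise_p(\psi,\delta,\kappa)\). By the
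triangle inequality,
\[
K\subset\Noise_p(\varphi,\delta,\kappa/2).
\]
For \(a\in\R^{B_p}\), define
\[
G_a=\sum_{n\in B_p}a_n\,\varphi\circ T^n,
\qquad
D_a=\{x\in X:w(x)=\tanh G_a(x)\}.
\]
We claim that for all large \(p\) there is \(a\) such that
\begin{equation}\label{few visits}
\#\{j\in B_p:T^jx\in D_a\cap K\}\leq\eta b
\qquad(x\in X).
\end{equation}

Extend \(a\) by zero to \(\Gamma_p\), and call it \emph{flat} if
\(|\widehat a(\chi)|\leq2\) for all \(\chi\). For a random filter, the real and
imaginary parts of the numbers \(\widehat a(\chi)\) are \(2b_{2p}\) jointly
Gaussian variables of variance at most \(1\). Each lies in \([-1,1]\) with
probability greater than \(1/2\). By Lemma~\ref{Sidak},
\begin{equation}\label{flat probability}
\mathbb P(a\text{ is flat})\geq4^{-2^kb}.
\end{equation}
If \(a\) is flat, then the operator
\(y\mapsto(\sum_na_ny_{j+n})_{j\in\Gamma_p}\) on \(\R^{\Gamma_p}\) has norm at
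most \(2\). Consequently, for all \(x,x'\in X\),
\begin{align}
\sum_{j\in B_p}G_a(T^jx)^2&\leq2^{k+2}b,\label{size bound}\\
\sum_{j\in B_p}\bigl(G_a(T^jx)-G_a(T^jx')\bigr)^2
&\leq2^{k+2}b\,L^2d_{2p}(x,x')^2.\label{Lipschitz bound}
\end{align}

Let \(s>0\), and cover \(X\) by \(N(X,d_{2p},s)\) sets of \(d_{2p}\)-diameter
less than \(s\). Call a pair \((E,J)\) admissible if \(E\) is one of these
sets, \(J\subset B_p\) has at least \(\eta b/2\) elements, and
\[
E\cap\bigcap_{j\in J}T^{-j}K\neq\varnothing.
\]
For each admissible pair fix a point \(x_{E,J}\) of this intersection. These
points do not depend on \(a\).

Suppose that \(a\) is flat and that \eqref{few visits} fails at \(x\). By
\eqref{size bound}, at most \(\eta b/2\) indices \(j\in B_p\) have
\(|G_a(T^jx)|>U\). On \(D_a\cap\{|G_a|\leq U\}\) we have \(G_a=u\). Hence there
is an admissible pair \((E,J)\) with \(x\in E\) and
\[
G_a(T^jx)=u(T^jx)\qquad(j\in J).
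\]
By \eqref{Lipschitz bound} and the Lipschitz bound for \(u\),
\begin{equation}\label{bad event}
\Bigl(\sum_{j\in J}
\bigl(G_a(T^jx_{E,J})-u(T^jx_{E,J})\bigr)^2\Bigr)^{1/2}
\leq(2^{k/2+1}+1)Ls\sqrt b.
\end{equation}

Now fix an admissible pair, and put \(y_i=\varphi(T^ix_{E,J})\) for
\(i\in B_{2p}\). The rows of the matrix \(M\) of Lemma~\ref{many parameters}
are \((\delta,\kappa/2)\)-noisy, and \((Ma)_j=G_a(T^jx_{E,J})\). By
\eqref{small ball}, a random filter satisfies \eqref{bad event} with
probability at most \((Cs)^{cb}\), where \(C\) depends neither on \(p\) nor on
\(s\).

Write \(S(s)=S(X,T,d,s)\). If \(p\) is large in terms of \(s\), there are at
most \(2^b\exp\bigl(2^kb(S(s)+1)\bigr)\) admissible pairs. So the probability
that \(a\) is flat and violates \eqref{few visits} is at most \(e^{b\Theta(s)}\),
where
\[
\Theta(s)=\log2+2^k(S(s)+1)+c\log(Cs).
\]
By \eqref{choice of metric}, \(\liminf_{s\searrow0}\Theta(s)=-\infty\). Fix
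\(s\) with \(\Theta(s)<-2^k\log4\). Comparing with \eqref{flat probability}, we
see that for all large \(p\) some flat \(a\) satisfies \eqref{few visits}. This
proves the claim.

Fix such \(p\) and \(a\), and put \(g=w-\tanh G_a\). For each \(J\subset B_p\)
with \(|J|>\eta b\), the compact sets
\[
\bigcap_{j\in J}T^{-j}\bigl(\{|g|\leq\sigma\}\cap K\bigr)
\]
decrease to the empty set as \(\sigma\searrow0\). Choose \(\sigma>0\) so that
all of them are empty, and so that \(\sigma<\min_X(1-|\tanh G_a|)\). Covering
a large box by disjoint translates of \(B_p\) gives
\[
\ocap\bigl(\{|g|\leq\sigma\}\cap K\bigr)\leq\eta.
\]
Since \(\pm g>\sigma\) on \(A_\pm\), we may take for \(v\) the truncation of
\(g/\sigma\) to \([-1,1]\).
\end{proof}

Theorem~\ref{boundary theorem} follows by iterating this proposition. From now
on we write
\[
H(\beta)=-\beta\log\beta-(1-\beta)\log(1-\beta).
\]
For \(\beta\leq1/2\), a set of size \(b\) has at most \(e^{H(\beta)b}\) subsets
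of size at most \(\beta b\).

\begin{proof}[Proof of Theorem~\ref{boundary theorem}]
Let \(A^1_-,A^1_+\) be disjoint closed sets. It suffices to find an open set
\(V\supset A^1_+\), disjoint from \(A^1_-\), whose boundary has the stated
property.

Fix a countable dense set \(\Psi\subset C(X,[0,1])\). Let
\((\psi_l,\delta_l,\kappa_l)_{l\geq1}\) list every element of
\(\Psi\times(\mathbb Q\cap(0,1))^2\) infinitely many times. Given \(A^l_\pm\),
apply Proposition~\ref{threshold proposition} with the \(l\)-th triple and
\(\eta=2^{-l}\). This gives \(p_l\geq l\) and \(v_l\), and we set
\(A^{l+1}_\pm=\{v_l=\pm1\}\). The sets \(\bigcup_lA^l_+\) and
\(\bigcup_lA^l_-\) are open and disjoint. Let \(V\) be the first of them. Then
\(\partial V\subset\{|v_l|<1\}\) for every \(l\).

Let \(\mu\) be ergodic with \(\alpha=\mu(\partial V)>0\). We must show that
\(h_\mu(T)=0\). The measure of a Borel set is at most its orbit capacity, so
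\begin{equation}\label{often quiet}
\mu\bigl(X\setminus\Noise_{p_l}(\psi_l,\delta_l,\kappa_l)\bigr)
\geq\alpha-2^{-l}.
\end{equation}
Take \(\psi\in\Psi\) and \(t\) with \(\mu(\psi=t)=0\), and let \(\mathcal P\)
be the partition into \(\{\psi<t\}\) and \(\{\psi\geq t\}\). Given
\(\beta\in(0,1/4)\), choose \(\gamma\in(0,1)\) with
\(\mu(|\psi-t|\leq\gamma)<\beta\). Choose a rational \(\kappa>0\) with
\(4\kappa^2\leq\beta\gamma^2\), and a rational \(\delta\) as in
Lemma~\ref{few quiet words} for \(\epsilon=\beta\).

By \eqref{often quiet} and the mean ergodic theorem, there are arbitrarily
large \(p\) for which the following holds on a set of measure at least
\(\alpha/2\): the word \((\psi(T^nx))_{n\in B_p}\) is
\((\delta,\kappa)\)-quiet, and at most \(\beta b_p\) of its entries are within
\(\gamma\) of \(t\). Such a word lies in one of the balls of
Lemma~\ref{few quiet words}, and differs from the center by more than
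\(\gamma\) in at most \(\beta b_p\) places. Hence the center determines the
\(\mathcal P\)-name of \(x\) on \(B_p\) up to \(2\beta b_p\) errors. So at most
\(e^{(\beta+H(2\beta))b_p}\) names cover a set of measure \(\alpha/2\). The
Shannon--McMillan theorem gives
\[
h_\mu(T,\mathcal P)\leq\beta+H(2\beta),
\]
and therefore \(h_\mu(T,\mathcal P)=0\). Countably many of these partitions
generate the Borel \(\sigma\)-algebra, and their finite joins have zero
entropy. Thus \(h_\mu(T)=0\).
\end{proof}

\section{Hub-and-spoke factors with small entropy}

\subsection{Rounding the radii}

Let \((X,T)\) be metrically small. Fix a continuous function
\(f_0:X\to[0,1]\), an integer \(q\geq1\) and \(\epsilon>0\). We shall round
\(f_0\) successively to the grids of mesh
\[
\gamma_l=2^{-l}/q\qquad(l\geq0).
\]
Say that a function \(g'\) is a \emph{\(\gamma\)-rounding} of \(g\) if
\[
\gamma\lfloor g/\gamma\rfloor\leq g'\leq\gamma\lceil g/\gamma\rceil.
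\]
In this case \(|g'-g|\leq\gamma\), and \(g'=g\) wherever \(g\in\gamma\Z\).
Moreover, for \(i\geq0\), every \(2^{-i}\gamma\)-rounding of \(g'\) is again a
\(\gamma\)-rounding of \(g\).

Choose \(\epsilon_l>0\) so small that the numbers
\(\beta_l=(2^k+2)\epsilon_l\) are at most \(1/2\) and
\begin{equation}\label{summable}
\sum_{l\geq0}\bigl(2^{k+1}\epsilon_l+H(\beta_l)+\beta_l\log2\bigr)<\epsilon.
\end{equation}
Put \(\kappa_l=\gamma_l\sqrt{\epsilon_l}/2\), and let \(\delta_l\) be given by
Lemma~\ref{few quiet words} for \(\kappa_l\) and \(\epsilon_l\).

Suppose that \(f_l:X\to[0,1]\) has been defined. Apply
Proposition~\ref{threshold proposition} with
\[
A_\pm=\{\cos(\pi f_l/\gamma_l)=\pm1\},
\qquad
(\psi,\delta,\kappa,\eta)=(f_l,\delta_l,\kappa_l,\epsilon_l).
\]
We obtain \(p_l\) and \(v_l\), where we take \(p_l\) so large that
\begin{equation}\label{large window}
1+b_{p_l}e^{\epsilon_lb_{p_l}}\leq e^{2\epsilon_lb_{p_l}}.
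\end{equation}
Write \(K_l=\Noise_{p_l}(f_l,\delta_l,\kappa_l)\).

The map \(t\mapsto\cos(\pi t/\gamma_l)\) takes each grid interval
\(I=[i\gamma_l,(i+1)\gamma_l]\subset[0,1]\) homeomorphically onto \([-1,1]\).
If \(f_l(x)\in I\), let \(f_{l+1}(x)\) be the point of \(I\) with
\[
\cos(\pi f_{l+1}(x)/\gamma_l)=v_l(x).
\]
When \(f_l(x)\) is a grid point, this gives \(f_{l+1}(x)=f_l(x)\) for either
choice of \(I\). Thus \(f_{l+1}\) is well defined and continuous, and it is a
\(\gamma_l\)-rounding of \(f_l\).

The functions \(f_l\) converge uniformly to a continuous function
\(f:X\to[0,1]\), which is a \(\gamma_l\)-rounding of \(f_l\) for every \(l\).
If \(|v_l(x)|=1\), then \(f_{l+1}(x)\in\gamma_l\Z\), and hence
\(f(x)=f_{l+1}(x)\). Therefore
\begin{equation}\label{on the grid}
\ocap\bigl(\{f\notin\gamma_l\Z\}\cap K_l\bigr)\leq\epsilon_l
\qquad(l\geq0).
\end{equation}

\subsection{Entropy bookkeeping}

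Put \(V=\{f_0>0\}\). The function \(f\) vanishes outside \(V\), so \(X_f\)
embeds in \(\Spoke(Y_V)\). We now show that each spoke adds a bounded amount to
the entropy of the base.

\begin{Proposition}\label{entropy proposition}
The function \(f\) is a \((1/q)\)-rounding of \(f_0\), and
\[
\htop(X_f)\leq\htop(Y_V)+\ocap(V)\log\max\{9,q+1\}+\epsilon.
\]
\end{Proposition}

\begin{proof}
Only the inequality remains to be proved. Fix \(\Lambda\in\N\), and let \(m\)
be large in terms of the first \(\Lambda\) steps of the construction. For
\(x\in X\) and \(n\in B_m\), put
\[
t_l(n)=\lfloor f(T^nx)/\gamma_l\rfloor,
\qquad
e_l(n)=t_{l+1}(n)-2t_l(n)\in\{0,1\}.
\]
Note that \(e_l(n)=0\) if \(f(T^nx)\in\gamma_l\Z\). Let \(W(\Lambda,m)\) be the
number of words \((t_\Lambda(n))_{n\in B_m}\) that occur as \(x\) varies. Such
a word determines \((f(T^nx))_{n\in B_m}\) to within \(\gamma_\Lambda\), so
\[
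\htop(X_f)\leq\sup_\Lambda\ \limsup_{m\to\infty}
\frac{\log W(\Lambda,m)}{b_m}.
\]

For each \(0\leq l<\Lambda\) we attach to \(x\) a \emph{record of level \(l\)},
in two parts.

Write \(p=p_l\). Fix a partition of \(B_m\) into
\(\lceil(2m+1)/(p+1)\rceil^k\) boxes with at most \(p+1\) points on each side.
For large \(m\) the number of boxes is at most \(2^kb_m/b_p\). Call a box
\emph{marked} if it contains a position \(n_0\) with \(T^{n_0}x\notin K_l\).
For each marked box choose such an \(n_0\). The word
\((f_l(T^{n_0+i}x))_{i\in B_p}\) is quiet, so it lies in one of the balls of
Lemma~\ref{few quiet words}. The first part of the record lists the marked
boxes and, for each of them, \(n_0\) and this ball. By \eqref{large window},
it has at most
\[
\exp\bigl(2^{k+1}\epsilon_lb_m\bigr)
\]
possible values.

A marked box is contained in \(n_0+B_p\). Thus the center of the ball supplies
a prediction \(z_l(n)\) for each \(n\) in the box. In each marked box, at most
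\(4\kappa_l^2b_p/\gamma_l^2=\epsilon_lb_p\) predictions differ from
\(f_l(T^nx)\) by more than \(\gamma_l\). Since \(|f-f_l|\leq\gamma_l\), the
others satisfy
\begin{equation}\label{good prediction}
|z_l(n)-f(T^nx)|\leq2\gamma_l.
\end{equation}
Say that \(n\) is \emph{predicted at level \(l\)} if it lies in a marked box
and satisfies \eqref{good prediction}.

Let \(E_l\) consist of the positions in marked boxes that are not predicted,
together with the positions in unmarked boxes at which
\(f(T^nx)\notin\gamma_l\Z\). There are at most \(2^k\epsilon_lb_m\) positions
of the first kind. Those of the second kind have \(T^nx\in K_l\), so by
\eqref{on the grid} there are at most \(2\epsilon_lb_m\) of them when \(m\) is
large. Hence \(|E_l|\leq\beta_lb_m\). The second part of the record lists the
set \(E_l\) and the digits \(e_l(n)\) for \(n\in E_l\). It has at most
\[
\exp\bigl((H(\beta_l)+\beta_l\log2)b_m\bigr)
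\]
possible values.

By \eqref{summable}, the records of all levels together take at most
\(e^{\epsilon b_m}\) values. They have the following property.
\begin{itemize}
\item[(\(\star\))] The record of level \(l\) determines which positions are
predicted at level \(l\), and it determines \(e_l(n)\) at every other position.
\end{itemize}
Indeed, a position that is not predicted either belongs to \(E_l\) or has
\(f(T^nx)\in\gamma_l\Z\), and in the latter case \(e_l(n)=0\).

Now fix all the records, as well as the base word, that is, the set
\[
P=\{n\in B_m:T^nx\in V\}.
\]
If \(n\notin P\), then \(t_\Lambda(n)=0\). Let \(n\in P\), and suppose that
\(n\) is predicted at some level. Let \(l<\Lambda\) be the largest such level.
By (\(\star\)), the digits \(e_{l+1}(n),\ldots,e_{\Lambda-1}(n)\) are known, so
\(t_{l+1}(n)\) determines \(t_\Lambda(n)\). By \eqref{good prediction},
\(f(T^nx)\) lies in a known interval of length \(8\gamma_{l+1}\). This leaves
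at most \(9\) values for \(t_{l+1}(n)\). If instead \(n\) is predicted at no
level, then all the digits are known, and \(t_\Lambda(n)\) is determined by
\(t_0(n)\in\{0,\ldots,q\}\).

As \(m\to\infty\), there are \(\exp\bigl((\htop(Y_V)+o(1))b_m\bigr)\) possible
sets \(P\), each of size at most \((\ocap(V)+o(1))b_m\). Therefore
\[
\limsup_{m\to\infty}\frac{\log W(\Lambda,m)}{b_m}
\leq\htop(Y_V)+\ocap(V)\log\max\{9,q+1\}+\epsilon.
\]
The right-hand side does not depend on \(\Lambda\), and the proposition
follows.
\end{proof}

\subsection{Factors of prescribed entropy}

The join of a family of factors of \(X\) is the image of \(X\) in their
product. We use two standard facts. The entropy of the join of two factors is
at most the sum of their entropies. The entropy of the join of an increasing
sequence of factors is the supremum of their entropies.

\begin{proof}[Proof of Theorem~\ref{lowering theorem}]
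For the first item, let \(r\geq2\). The orbit of \(x\) is infinite, so \(x\)
has an open neighborhood \(O\), disjoint from \(A\), with \(r\) pairwise
disjoint translates. Then \(\ocap(O)\leq1/r\). Choose a continuous
\(f_0:X\to[0,1]\) that vanishes outside \(O\) and has \(f_0(x)=1\). The set
\(V=\{f_0>0\}\) satisfies
\[
\ocap(V)\leq1/r,
\qquad
\htop(Y_V)\leq H(1/r).
\]
Proposition~\ref{entropy proposition}, with \(q=1\) and \(\epsilon/2\) in place
of \(\epsilon\), gives \(f\) with \(f(x)=1\), \(f=0\) on \(A\), and
\[
\htop(X_f)\leq H(1/r)+\frac{\log9}{r}+\frac\epsilon2.
\]
For large \(r\) this is less than \(\epsilon\), and we take \(Z=X_f\).

For the second item, we may assume that \(\htop(Y)<t<\htop(X)\). We claim that
for every factor \(Z\) of \(X\) with \(\htop(Z)<t\) and every \(\epsilon>0\),
there is an intermediate factor \(X\to Z'\to Z\) with
\[
t-\epsilon\leq\htop(Z')<t.
\]

Fix a compatible metric. For each \(r\in\N\) and each nonperiodic \(x\), the
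construction above gives a function \(g\) with \(g(x)=1\) and
\(\htop(X_g)<\epsilon\), which vanishes outside the ball of radius \(1/r\)
about \(x\). For each \(r\), countably many of the open sets \(\{g>0\}\) cover
the nonperiodic points. Let \(g_1,g_2,\ldots\) list the functions so selected.
They separate each nonperiodic point from every other point of \(X\).

Let \(Z^{(i)}\) be the join of \(Z,X_{g_1},\ldots,X_{g_i}\), with
\(Z^{(0)}=Z\), and let \(Z^{(\infty)}\) be the join of all these factors. An
ergodic measure of positive entropy is concentrated on the nonperiodic points,
and the map \(X\to Z^{(\infty)}\) is injective on this Borel set. So this map
preserves the entropy of every such measure. By the variational principle,
\[
\sup_i\htop(Z^{(i)})=\htop(Z^{(\infty)})=\htop(X)>t.
\]
Let \(i\) be the largest index with \(\htop(Z^{(i)})<t\). Since
\[
t\leq\htop(Z^{(i+1)})\leq\htop(Z^{(i)})+\epsilon,
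\]
the factor \(Z'=Z^{(i)}\) is as claimed.

Starting from \(Y\), apply the claim repeatedly with
\(\epsilon=1,\frac12,\frac13,\ldots\). We obtain an increasing sequence of
factors whose entropies tend to \(t\) from below. Their join has entropy \(t\).
\end{proof}

\subsection{Inverse limits}

\begin{proof}[Proof of Theorem~\ref{limit theorem}]
The implication \((2)\Rightarrow(3)\) is immediate. If \((3)\) holds, then
Proposition~\ref{entropy proposition} approximates any \(f_0\) to within
\(1/q\) by a function \(f\) with \(\htop(X_f)<\infty\). This gives \((4)\).

Assume \((4)\), and choose a dense sequence \(g_1,g_2,\ldots\) with
\(\htop(X_{g_i})<\infty\). The join of \(X_{g_1},\ldots,X_{g_i}\) has finite
entropy. Since the functions \(g_i\) separate points, \(X\) is the inverse
limit of these joins. This gives \((1)\).

Finally, let \(X\) be the inverse limit of systems \(X_i\) with entropies
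\(h_i<\infty\). We may assume that the projections \(\pi_i:X\to X_i\) are onto,
so that \(h_i\) is nondecreasing. Let \(\rho_i\leq1\) be a compatible metric on
\(X_i\), and put
\[
s_i=e^{-i(1+h_i)},
\qquad
d(x,y)=\max_{i\geq1}s_i\,\rho_i(\pi_ix,\pi_iy).
\]
Then \(d\) is a compatible metric on \(X\). Suppose that \(s_{i+1}<s\leq s_i\).
The terms of index greater than \(i\) are at most \(s_{i+1}\), and the maximum
of the first \(i\) terms is the pullback of a compatible metric on \(X_i\).
Hence
\[
S(X,T,d,s)\leq h_i\leq\frac{\log(1/s)}{i}.
\]
Thus \(\overline{\mdim}_M(X,T,d)=0\), which proves \((1)\Rightarrow(2)\).
\end{proof}

\subsection{Concluding remarks}

In a metrically small system, Theorem~\ref{lowering theorem} separates two
distinct points by a factor of arbitrarily small entropy, unless both are
periodic. Conversely, suppose that the factors of finite entropy of a system
separate points. By the Lindel\"of property of the complement of the diagonal,
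countably many of them do so, and the system is an inverse limit of systems of
finite entropy. So a system with at most one periodic point is metrically small
if and only if, for every \(\epsilon>0\), its factors of entropy less than
\(\epsilon\) separate points.

For two periodic points we obtain less. Apply
Proposition~\ref{entropy proposition} with \(q=1\), and use the trivial bounds
\(\htop(Y_V)\leq\log2\) and \(\ocap(V)\leq1\). Since \(\log18<3\), any two
disjoint closed sets in a metrically small system are separated by a factor of
entropy less than \(3\). We do not know whether, for a pair of periodic points,
this constant can always be made arbitrarily small.

\end{document}
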